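\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}
\usepackage{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\CP}{\mathbb{CP}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\K}{\mathcal{L}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\NE}{\overline{NE}}

\title{Alexander Modules and Cuspidal Plane Models of Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14H50, 14H10, 14J26, 32S55}

\begin{document}

\begin{abstract}
Let $V\subset\CP^{2}$ be an irreducible curve of geometric genus $g$. From the Hodge structure on the Alexander module of its complement, we obtain a bound for an adjoint divisor of $V$ which does not grow with the degree of $V$. We deduce that a general curve of genus $g\geq 55$ admits no injective morphism to $\CP^{2}$. This gives a negative answer to the question of whether every smooth projective curve is the normalization of a cuspidal plane curve. More precisely, every plane model of such a curve has more than $\frac{4}{81}g(g-55)$ self-crossings, and this order of growth is optimal. We also show that the curves which do inject into $\CP^{2}$ have a Zariski closure of dimension $2g+O(1)$ in the moduli space.
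\end{abstract}

\maketitle

\section{Introduction}

Let $C$ be a smooth connected complex projective curve of genus $g$. A {\it plane model} of $C$ is an irreducible curve $V\subset\CP^{2}$ whose normalization is $C$. If $r_{x}$ is the number of branches of $V$ at $x$, we call
$$c(V)=\sum_{x\in V}(r_{x}-1)$$
the number of {\it self-crossings} of $V$. The model is {\it cuspidal} if $c(V)=0$. So $C$ has a cuspidal model exactly when there is an injective morphism $C\rightarrow\CP^{2}$.

Every curve embeds in $\CP^{3}$ and has a nodal plane model. It is a long-standing question whether every curve has a cuspidal one; see \cite{Go} and \cite{BV} for recent accounts. Hyperelliptic curves do, and hence so do all curves of genus at most $3$. Piene (\cite{Pi}) studied which space curves have a cuspidal linear projection, and showed that a general canonical curve of genus $4$ has none. Ballico and Ventura (\cite{BV}) investigated such projections for curves on quadrics. An obstruction of this kind concerns one embedding at a time, whereas the question allows models of arbitrarily large degree.

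In another direction, there are strong restrictions on the singularities of a cuspidal curve of given genus. Using the logarithmic Bogomolov--Miyaoka--Yau inequality, Orevkov (\cite{Or}) bounded the degree of a rational cuspidal curve in terms of its largest multiplicity, and Tono (\cite{To}) showed that there are at most $(21g+17)/2$ cusps. Heegaard Floer homology constrains their semigroups (\cite{BCG}, \cite{BHL}). These results do not involve the complex structure of $C$. To our knowledge, no smooth curve was previously known to lack a cuspidal model.

We show here that a general curve of genus at least $55$ has no cuspidal model. For one step (Lemma \ref{lpure}) we adopt the method used by Liu (\cite{Liu}) for Alexander modules of hypersurface complements, following Libgober (\cite{Lib}), Maxim (\cite{Ma}) and Dimca--Libgober (\cite{DL}). A transversal hyperplane at infinity gives a base change isomorphism, and Artin vanishing then controls the cohomology below the middle degree, together with its Hodge structure. What remains in the middle degree is measured by an Euler characteristic. For a plane model,
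$$\chi(\CP^{2}\setminus V)=2g+1+c(V),$$
and this number sees neither the degree nor the cusps. We turn it into a bound for an adjoint divisor, and then into a bound for the number of moduli of $C$.

Throughout, $g\geq 2$, cohomology has complex coefficients unless others are indicated, and $\M_{g}$ is the moduli space of curves of genus $g$. For an integer $c\geq 0$, we write $\M_{g}(c)\subset\M_{g}$ for the set of curves having a plane model $V$, of any degree, with $c(V)\leq c$.

We now state the results in the order in which they are proved. Section 2 collects what we need on Alexander modules, extremal rays and families of curves.

In section 3, we study the Milnor fibre $F=\{f=1\}\subset\C^{3}$ of a reduced homogeneous equation $f$ of $V$.

\begin{thm}\label{t1}
Let $V$ be a plane model of $C$ of degree $d$, and set $j=d/(d-1)$.

(a) If $Y$ is a smooth projective surface birational to $F$, then
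$$\chi(\OO_{Y})\leq 1+\frac{d-1}{2}\,\bigl(2g+1+c(V)\bigr).$$

(b) Let $\CP^{2}\dashrightarrow S$ be a birational map to a smooth projective surface, such that the transform of $V$ is smooth, and identify this transform with $C$. If $C+jK_{S}$ is nef, then
$$(C+jK_{S})^{2}\leq\frac{9}{2}\,j\,\bigl(2g+2+c(V)\bigr).$$
\end{thm}

In section 4, we apply successive adjunction to the pair $(S,C)$. The outcome is that a curve with few self-crossings either has a linear series of small degree, or depends on few moduli.

\begin{thm}\label{t2}
Fix $g$, $c$ and a real number $T\geq 3$. There is a Zariski closed subset $W\subset\M_{g}$ with
$$\dim W\leq g+18+\frac{27\,(2g+c+2)}{3T-4}$$
such that every curve in $\M_{g}(c)\setminus W$ has either a nonconstant map to $\CP^{1}$ of degree less than $2T$, or a plane model of degree less than $3T$.
\end{thm}

Section 5 contains our main result.

\begin{thm}\label{t3}
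Let $g\geq 55$. There is a nonempty Zariski open subset of $\M_{g}$ such that every plane model $V$ of every curve $C$ in this subset satisfies
$$c(V)>\frac{4}{81}\,g\,(g-55).$$
In particular, $C$ admits no injective morphism to $\CP^{2}$.
\end{thm}

The classical nodal model of a general curve, of degree $\lceil 2g/3\rceil+2$, has $\frac{2}{9}g^{2}+O(g)$ self-crossings. So allowing arbitrary degrees and arbitrary singularities gains at most a constant factor. Note also that Theorem \ref{t3} holds on a Zariski open set, and not only for very general curves. It therefore gives examples over number fields (Corollary \ref{cnumber}).

In the same section we determine the size of $\M_{g}(c)$ for all $c$, up to the values of the constants.

\begin{thm}\label{t4}
For all $g\geq 2$ and $c\geq 0$, the Zariski closure of $\M_{g}(c)$ in $\M_g$ satisfies
$$\min\Bigl\{3g-3,\ 2g-5+\frac{2c}{g}\Bigr\}\leq\dim\overline{\M_{g}(c)}\leq 2g+109+\frac{54c}{g}.$$
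For cuspidal models, $2g-1\leq\dim\overline{\M_{g}(0)}\leq 2g+109$.
\end{thm}

\textbf{Note.} The constants have not been optimized. We do not decide whether a general curve of genus $4\leq g\leq 54$ has a cuspidal model, and we work only over $\C$.

\section{Preliminaries}

\subsection{Alexander modules and the Milnor fibre}
Let $V=\{f=0\}$ be a plane model of $C$ of degree $d$, and set $U=\CP^{2}\setminus V$. Since $g\geq 2$, we have $d\geq 4$. The normalization has $r_{x}$ points over $x\in V$, so $\chi(V)=2-2g-c(V)$ and
\begin{equation}\label{echi}
\chi(U)=2g+1+c(V).
\end{equation}
As $V$ is irreducible, $H_{1}(U,\Z)=\Z/d$, generated by a meridian. In particular $H^{1}(U)=0$.

The Milnor fibre $F$ is a smooth connected affine surface, and $F\rightarrow U$ is an unramified cover with group $\mu_{d}$. Its function field is obtained from that of the plane by adjoining a $d$-th root of an affine equation of $V$. This extension is totally ramified along $V$. We have
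$$H^{i}(F)=\bigoplus_{\zeta^{d}=1}H^{i}(U,\K_{\zeta}),$$
where $\K_{\zeta}$ is the rank one local system with monodromy $\zeta$ around $V$.

Fix a line $H$ transversal to $V$, and put $\C^{2}=\CP^{2}\setminus H$ and $\U=U\setminus H$. The {\it first Alexander module} of $\U$ is the first homology group of its infinite cyclic cover, with the action of the deck group. It is isomorphic to $H_{1}(F)$ with the monodromy action (\cite{Liu}, Corollary 6.5), and we will work with it in this form. Let $h$ be the restriction of $f$ to the plane in $\C^{3}$ lying over $H$, and set $F_{h}=\{h=1\}\subset F$. The binary form $h$ has $d$ distinct roots.

\subsection{Extremal rays}
Let $S$ be a smooth projective rational surface, and let $\NE(S)$ be its closed cone of curves. By Mori's theorem (\cite{KM}, Theorems 1.24 and 1.28), $\NE(S)$ has extremal rays on which $K_{S}$ is negative, and each of them is spanned by a curve $R$ of one of three types:
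\begin{itemize}
\item a $(-1)$-curve, with $-K_{S}\cdot R=1$;
\item a fibre of a ruling of a Hirzebruch surface $S=\mathbb{F}_{e}$, with $-K_{S}\cdot R=2$;
\item a line in $S=\CP^{2}$, with $-K_{S}\cdot R=3$.
\end{itemize}

\begin{definition}
For an integral curve $\Gamma\subset S$ of geometric genus $g$, set
$$m(S,\Gamma)=\min_{R}\frac{\Gamma\cdot R}{-K_{S}\cdot R},$$
where $R$ runs over the curves above. The minimum exists because all the ratios lie in $\frac{1}{6}\Z_{\geq 0}$.
\end{definition}

\begin{lem}\label{lnef}
The divisor $\Gamma+xK_{S}$ is nef for every real $x$ with $1\leq x\leq m(S,\Gamma)$.
\end{lem}

\begin{proof}
Otherwise it is negative on a class $z$ spanning an extremal ray of $\NE(S)$. The definition of $m(S,\Gamma)$ forces $K_{S}\cdot z\geq 0$, so $\Gamma\cdot z<0$. The cone $\NE(S)$ is generated by $\Gamma$ and by the classes in $\NE(S)$ which meet $\Gamma$ nonnegatively. Hence $z$ is a positive multiple of $\Gamma$, and $K_{S}\cdot\Gamma\geq 0$. But then
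$$(\Gamma+xK_{S})\cdot\Gamma=2p_{a}(\Gamma)-2+(x-1)K_{S}\cdot\Gamma>0,$$
a contradiction.
\end{proof}

\subsection{Families of curves}
We use two classical facts about $\M_{g}$. For $k\geq 2$, the curves of gonality at most $k$ form a closed subset of dimension
\begin{equation}\label{egon}
\min\{3g-3,\ 2g+2k-5\},
\end{equation}
see \cite{AC}. By the Brill--Noether theorem (\cite{GH}), there is a nonempty Zariski open subset of $\M_{g}$ whose curves have no $g^{1}_{k}$ with $2k<g+2$ and no $g^{2}_{k}$ with $3k<2g+6$.

We also need the following parameter count, whose main step is due to Arbarello and Cornalba (\cite{AC}).

\begin{lem}\label{lcount}
Fix a smooth projective rational surface $S_{0}$, a class $\gamma\in\mathrm{Pic}(S_{0})$, and integers $r\geq 0$ and $y$. Consider all pairs $(S,\Gamma)$, where $S\rightarrow S_{0}$ is a composition of $r$ point blow-ups, and $\Gamma\subset S$ is an integral curve of geometric genus $g$ with $-K_{S}\cdot\Gamma=y$, whose image in $S_{0}$ has class $\gamma$. The normalizations of these curves lie in a closed subset of $\M_{g}$ of dimension at most
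$$2r+\max\{g,\ g-1+y\}.$$
\end{lem}

\begin{proof}
Sequences of $r$ blow-ups of $S_{0}$ are parametrized by a variety $Q$ of dimension $2r$. The curve $\Gamma$ is the strict transform of its image in $S_{0}$. Integrality, geometric genus and multiplicities are constructible in families, so our pairs form a constructible subset of $Q\times|\gamma|$. After a finite stratification the curves can be normalized simultaneously, and each stratum maps to $\M_{g}$. It remains to bound the dimension of the fibres over $Q$.

So fix $S$, and let $Z$ be a smooth irreducible locally closed subset of a linear system on $S$, consisting of such curves $\Gamma$ and admitting a simultaneous normalization. Let $\nu:C\rightarrow S$ be the normalization of a member $\Gamma$, and set $N_{\nu}=\nu^{\ast}T_{S}/T_{C}$. Over the smooth part of $\Gamma$, the characteristic map $T_{\Gamma}Z\rightarrow H^{0}(C,N_{\nu})$ agrees with the injection $T_{\Gamma}Z\rightarrow H^{0}(\Gamma,\OO_{\Gamma}(\Gamma))$. Therefore $T_{\Gamma}Z$ injects into $H^{0}(C,N_{\nu}/\mathrm{torsion})$.

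The line bundle $N_{\nu}/\mathrm{torsion}$ has degree at most $2g-2+y$. If its degree is at most $2g-2$, it has at most $g$ independent sections. Otherwise it has at most $g-1+y$, by Riemann--Roch.
\end{proof}

\section{Bounding the Adjoint Divisor by the Alexander Module}

This section is devoted to Theorem \ref{t1}. The first step is to compare the Alexander module with the line at infinity. The result is known (see \cite{Lib}, \cite{DL} and \cite{Liu}). We prove it by the base change argument of \cite{Liu}, Lemma 3.1, specialized at the $d$-th roots of unity.

\begin{lem}\label{lpure}
The restriction $H^{1}(F)\rightarrow H^{1}(F_{h})$ is injective, and $H^{1}(F)$ is pure of weight one. Hence $b_{1}(F)=2q(Y)$ for every smooth projective compactification $Y$ of $F$.
\end{lem}

\begin{proof}
We have a square of open inclusions
$$\xymatrix{
\U \ar[r]^{l} \ar[d]_{k'} & \C^{2} \ar[d]^{k} \\
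U \ar[r]^{l'} & \CP^{2}.
}$$
Let $\K$ be the restriction of $\K_{\zeta}$ to $\U$. Near each point of $V\cap H$, the curves $V$ and $H$ are coordinate axes, so the K\"unneth formula gives $k_{!}Rl_{\ast}\K\cong Rl'_{\ast}k'_{!}\K$. Taking cohomology,
$$H^{i}(U,U\cap H;\K_{\zeta})\cong H^{i}_{c}(\C^{2},Rl_{\ast}\K).$$
The complex $Rl_{\ast}\K[2]$ is perverse because $l$ is an affine open inclusion. By Artin vanishing on $\C^{2}$ (\cite{Di}, Section 5.2), the right hand side is zero for $i<2$. Summing over $\zeta$ proves the injectivity.

The smooth completion of $F_{h}$ is the plane curve $\{h=w^{d}\}$, and each of its $d$ points at infinity is fixed by $\mu_{d}$. So $\mu_{d}$ acts trivially on $\mathrm{Gr}^{W}_{2}H^{1}(F_{h})$. Morphisms of mixed Hodge structures are strict, hence $\mu_{d}$ also acts trivially on $\mathrm{Gr}^{W}_{2}H^{1}(F)$. This space is then a quotient of $H^{1}(F)^{\mu_{d}}=H^{1}(U)=0$. Thus $H^{1}(F)=W_{1}H^{1}(F)=H^{1}(Y)$.
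\end{proof}

\medskip
\textbf{Proof of Theorem \ref{t1}.}
(a) Since $\chi(\OO_{Y})$ is a birational invariant, we may take $Y$ to be a $\mu_{d}$-equivariant compactification of $F$. The surfaces $F$ and $U$ are affine, so they have no cohomology above degree $2$. Using $\chi(F)=d\chi(U)$, $b_{1}(U)=0$ and Lemma \ref{lpure}, we get
\begin{equation}\label{eb2}
b_{2}(F)-b_{2}(U)=(d-1)\chi(U)+2q(Y).
\end{equation}
The left hand side is the total dimension of the nontrivial eigenspaces of $\mu_{d}$ on $H^{2}(F)$.

The kernel of $H^{2}(Y)\rightarrow H^{2}(F)$ is spanned by classes of curves. So $H^{2,0}(Y)\oplus H^{0,2}(Y)$ injects into $H^{2}(F)$. This space has no nonzero invariant vector, because an invariant holomorphic $2$-form on $Y$ descends to a $2$-form without poles on $\CP^{2}$. Therefore (\ref{eb2}) gives
$$2p_{g}(Y)\leq(d-1)\chi(U)+2q(Y).$$
Now (a) follows from $\chi(\OO_{Y})=1-q(Y)+p_{g}(Y)$ and (\ref{echi}).

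(b) Choose $Y$ so that the rational map $F\dashrightarrow S$ becomes a morphism $\pi:Y\rightarrow S$. It has degree $d$. Write $K_{Y}=\pi^{\ast}K_{S}+R_{\pi}$, where $R_{\pi}$ is the effective divisor defined by the Jacobian. We claim that
\begin{equation}\label{eram}
R_{\pi}\geq\Bigl(1-\frac{1}{d}\Bigr)\pi^{\ast}C.
\end{equation}
Let $G$ be a component of $\pi^{\ast}C$, of multiplicity $a$. If $G$ dominates $C$, then $a=d$, and $G$ has multiplicity $d-1$ in $R_{\pi}$. If $G$ maps to a point, use the smoothness of $C$ to choose coordinates $(s,w)$ centred at that point with $C=\{s=0\}$. Then
$$\mathrm{ord}_{G}\,\pi^{\ast}(ds\wedge dw)\geq\mathrm{ord}_{G}\,\pi^{\ast}s+\mathrm{ord}_{G}\,\pi^{\ast}w-1\geq a.$$
This proves (\ref{eram}).

Put $A=C+jK_{S}$. By (\ref{eram}), $K_{Y}$ is the sum of the nef divisor $\pi^{\ast}A/j$ and an effective $\Q$-divisor. There is nothing to prove if $A^{2}=0$. Otherwise $Y$ is of general type, and the volume of $K_{Y}$ is at least $dA^{2}/j^{2}$. This volume is the number $K^{2}$ of the minimal model of $Y$, which is at most $9\chi(\OO_{Y})$ by the Bogomolov--Miyaoka--Yau inequality (\cite{BHPV}, Chapter VII). Since $j^{2}/d=j/(d-1)$, part (a) yields
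$$A^{2}\leq 9j\Bigl(\frac{1}{d-1}+\frac{\chi(U)}{2}\Bigr)\leq\frac{9}{2}\,j\,\bigl(\chi(U)+1\bigr).$$
By (\ref{echi}), this is the assertion. \qed

\begin{remark}
A bound of the same shape for $K_{S}+C$, with a better constant, can also be extracted from the logarithmic Bogomolov--Miyaoka--Yau inequality used in \cite{Or} and \cite{To}. What matters below is only that the bound is linear in $g+c(V)$ and uniform in $d$.
\end{remark}

\section{Adjunction and the Number of Moduli}

Fix $g$ and $c$, and set
$$B=\frac{9}{2}(2g+c+2).$$
Let $V$ be a plane model of $C$ of degree $d$, with $c(V)\leq c$. We keep the notation $j=d/(d-1)$, and note that $1<j\leq 4/3$.

We look for a rational surface on which Lemma \ref{lcount} gives a small number. Contracting a $(-1)$-curve decreases $r$ but increases $y$, so the question is where to stop. The process itself is the classical termination of adjunction of Castelnuovo and Enriques, in the language of Mori theory. For its use on curves of large self-intersection, see Reid \cite{Re}, and compare Hartshorne \cite{Ha}.

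\subsection{The adjunction process}
Blow up $\CP^{2}$ until the strict transform of $V$ is smooth. Starting from this pair $(S,\Gamma)$, choose a curve $R$ which computes $m(S,\Gamma)$. If $R$ is a $(-1)$-curve, contract it, replace $\Gamma$ by its image, and repeat. Otherwise stop, and let $\tau$ be the final value of $m(S,\Gamma)$. The last surface is either a Hirzebruch surface or the plane. Accordingly,
\begin{equation}\label{eend}
C\text{ has a map to }\CP^{1}\text{ of degree }2\tau,\text{ or a plane model of degree }3\tau.
\end{equation}

From now on, assume that $\tau\geq 3$. Let $(X_{0},C_{0})$ be the first pair in the process with $m(X_{0},C_{0})\geq 2$. Each curve contracted before this point has intersection number $0$ or $1$ with $\Gamma$, so $C_{0}$ is smooth. Write the remaining steps as
$$X_{0}\rightarrow X_{1}\rightarrow\cdots\rightarrow X_{n}.$$
Let $C_{i}\subset X_{i}$ be the image of $C_{0}$, and let $K_{i}$ be the canonical divisor of $X_{i}$. Put $m_{0}=2$ and $m_{i+1}=m(X_{i},C_{i})$ for $0\leq i\leq n$. For $1\leq i\leq n$, the integer $m_{i}$ is the multiplicity of $C_{i}$ at the centre of the blow-up $X_{i-1}\rightarrow X_{i}$.

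The divisor $C_{i-1}+m_{i}K_{i-1}$ is the pull-back of $C_{i}+m_{i}K_{i}$. By Lemma \ref{lnef} and induction on $i$, the first of these is nef, hence so is the second, and $m_{i+1}\geq m_{i}$. Thus
$$2=m_{0}\leq m_{1}\leq\cdots\leq m_{n}\leq m_{n+1}=\tau.$$

We follow the two integers
$$u_{i}=-K_{i}^{2},\qquad y_{i}=-K_{i}\cdot C_{i}.$$
For $1\leq i\leq n$ they satisfy
\begin{equation}\label{erec}
u_{i}=u_{i-1}-1,\qquad y_{i}=y_{i-1}+m_{i},
\end{equation}
and $u_{n}$ is $-8$ or $-9$. On $X_{n}$, the nef divisor $C_{n}+\tau K_{n}$ is numerically either zero or a positive multiple of a fibre. So
\begin{equation}\label{elast}
(C_{n}+\tau K_{n})^{2}=0,\qquad y_{n}+\tau u_{n}\geq 0.
\end{equation}

Finally, $A=C_{0}+jK_{0}$ is nef by Lemma \ref{lnef}, and Theorem \ref{t1} gives
\begin{equation}\label{evol}
A^{2}\leq jB.
\end{equation}
The next lemma transports this one inequality to every stage of the process.

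\begin{lem}\label{lkey}
Set $\varepsilon=B/(\tau-j)$. For $0\leq i\leq n$ and $m_{i}\leq x\leq m_{i+1}$, we have
$$y_{i}+xu_{i}\leq x\varepsilon.$$
\end{lem}

\begin{proof}
Let $\sigma_{i}:X_{0}\rightarrow X_{i}$ be the contraction, and let $E_{l}$ be the total transform on $X_{0}$ of the exceptional curve of $X_{l-1}\rightarrow X_{l}$. Then
$$C_{0}+xK_{0}=N+\sum_{l=1}^{i}(x-m_{l})E_{l},\qquad\text{where } N=\sigma_{i}^{\ast}(C_{i}+xK_{i}).$$
Here $N$ is nef by Lemma \ref{lnef}, and the sum is effective. Since $A$ is nef and $x\geq j$,
\begin{equation}\label{eNA}
N\cdot A\leq(C_{0}+xK_{0})\cdot A=\frac{x}{j}A^{2}-\Bigl(\frac{x}{j}-1\Bigr)C_{0}\cdot A\leq xB.
\end{equation}
The same decomposition, with $i=n$ and $x=\tau$, writes $C_{0}+\tau K_{0}$ as the sum of a nef divisor and an effective one. Hence
$$0\leq N\cdot(C_{0}+\tau K_{0})=N\cdot A+(\tau-j)\,N\cdot K_{0}.$$
By the projection formula, $N\cdot K_{0}=-(y_{i}+xu_{i})$. Together with (\ref{eNA}), this gives $(\tau-j)(y_{i}+xu_{i})\leq xB$.
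\end{proof}

\subsection{Boundedness}
We have no bound on the degree of $V$. The numerical data of the process, however, are bounded. This is what gives statements in the Zariski topology.

\begin{prop}\label{pbound}
For fixed $g$ and $c$, and $\tau\geq 3$, there are only finitely many possibilities for $n$, the multiplicities $m_{1},\ldots,m_{n}$, the surface $X_{n}$ and the class of $C_{n}$.
\end{prop}

\begin{proof}
We first bound $n$. The divisor $N=C_{0}+2K_{0}$ is nef, and $\frac{2}{j}A-N$ is a positive multiple of $C_{0}$. So $N^{2}\leq 4A^{2}/j^{2}\leq 4B$ by (\ref{evol}). Let
$$t_{0}=-K_{0}\cdot N=y_{0}+2u_{0}.$$
Lemma \ref{lkey} gives $t_{0}\leq 2B$, since $\tau-j>1$. Also $2t_{0}=N\cdot C_{0}-N^{2}\geq-4B$. By the adjunction formula, $N^{2}=2g-2-3y_{0}-4u_{0}$. It follows that
\begin{equation}\label{estart}
2u_{0}=N^{2}+3t_{0}-(2g-2)\leq 10B,\qquad y_{0}=t_{0}-2u_{0}\geq-12B.
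\end{equation}
In particular $n=u_{0}-u_{n}\leq 5B+9$.

Next we show that $\tau\leq 24B^{2}+2$. Suppose not. Then $\varepsilon<1/(24B)<1/2$. Let $k$ be the least index with $u_{k}\leq 0$. If $k\geq 1$, then $u_{k-1}=1$, and Lemma \ref{lkey} with $i=k-1$ and $x=m_{k}$ gives
$$m_{k}/2\leq-y_{k-1}\leq-y_{0}\leq 12B.$$
So $m_{k}\leq 24B$, and this also holds if $k=0$. Now apply Lemma \ref{lkey} with $i=k$ and $x=m_{k}$. The integer $t=y_{k}+m_{k}u_{k}$ satisfies $t\leq m_{k}\varepsilon<1$, hence $t\leq 0$. By (\ref{erec}) and (\ref{elast}),
$$0\leq y_{n}+\tau u_{n}=t+(\tau-m_{k})u_{k}-\sum_{l=k+1}^{n}(\tau-m_{l}).$$
No term on the right is positive, and $\tau>m_{k}$. Therefore $t=u_{k}=y_{k}=0$, and $m_{l}=\tau$ for all $l>k$. Then $C_{k}+\tau K_{k}$ is the pull-back of $C_{n}+\tau K_{n}$, so its square is zero. As $K_{k}^{2}=K_{k}\cdot C_{k}=0$, we get $C_{k}^{2}=0$ and $p_{a}(C_{k})=1$. This contradicts $g\geq 2$.

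Thus $n$, $\tau$ and all the $m_{l}$ are bounded, and so is
$$p_{a}(C_{n})=g+\sum_{l=1}^{n}\binom{m_{l}}{2}.$$
If $X_{n}=\CP^{2}$, then $C_{n}$ has degree $3\tau$, and we are done. If $X_{n}=\mathbb{F}_{e}$, write $C_{n}\sim a\Sigma+b\Phi$, where $\Phi$ is a fibre, $\Sigma$ is a section with $\Sigma^{2}=-e$, and $a=2\tau\geq 6$. We have $b-ae=C_{n}\cdot\Sigma\geq 0$, so
$$p_{a}(C_{n})=(a-1)\Bigl(b-1-\frac{ae}{2}\Bigr)\geq(a-1)\Bigl(\frac{b}{2}-1\Bigr).$$
This bounds $b$, and hence $e$.
\end{proof}

\subsection{Proof of Theorem \ref{t2}}
Let $C\in\M_{g}(c)$, and run the process on a plane model with at most $c$ self-crossings. If $\tau<T$, then (\ref{eend}) is the required conclusion. Assume that $\tau\geq T$. Since $j\leq 4/3$,
\begin{equation}\label{eeps}
2\varepsilon\leq\frac{2B}{T-4/3}=\frac{27\,(2g+c+2)}{3T-4}.
\end{equation}
We will place $C$ in one of the closed sets of Lemma \ref{lcount}, of dimension at most $g+18+2\varepsilon$.

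{\it Case 1: $y_{0}>0$.} Use the pair $(X_{0},C_{0})$, with $S_{0}=X_{n}$ and $r=n\leq u_{0}+9$. By Lemma \ref{lkey} with $i=0$ and $x=2$, the dimension is at most
$$2(u_{0}+9)+g-1+y_{0}\leq g+17+2\varepsilon.$$

{\it Case 2: $y_{0}\leq 0$.} By (\ref{elast}), $y_{n}\geq 8\tau>0$. So there is an index $i<n$ with
$$y_{i}\leq 0<y_{i+1}=y_{i}+m_{i+1}.$$
Lemma \ref{lkey} with $x=m_{i+1}$ gives
$$u_{i}\leq\varepsilon-\frac{y_{i}}{m_{i+1}}<\varepsilon+1.$$
Use the pair $(X_{i},C_{i})$. Take $S_{0}=X_{n}$ if $X_{n}$ is a Hirzebruch surface, and $S_{0}=X_{n-1}\cong\mathbb{F}_{1}$ if $X_{n}=\CP^{2}$. In both cases $r=u_{i}+8$. Since $y_{i}\leq 0$, the dimension is at most
$$2(u_{i}+8)+g<g+18+2\varepsilon.$$

By Proposition \ref{pbound}, only finitely many data $(S_{0},\gamma,r,y)$ arise in these two cases, as $C$ and its model vary. Let $W$ be the union of the corresponding closed sets. By (\ref{eeps}), it has the required dimension. \qed

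\section{Plane Models of General Curves}

\subsection{Proof of Theorem \ref{t3}}
Let $g\geq 55$, and apply Theorem \ref{t2} with
$$c=\Bigl\lfloor\frac{4}{81}\,g\,(g-55)\Bigr\rfloor,\qquad T=\frac{2g+6}{9}.$$
Then $3T-4=(2g-6)/3$, and
$$81(2g+c+2)\leq 4g^{2}-58g+162<4g^{2}-54g+126=(2g-21)(2g-6).$$
Therefore
$$\dim W\leq g+18+\frac{81(2g+c+2)}{2g-6}<3g-3,$$
and $W$ is a proper closed subset of $\M_{g}$.

We have $2T\leq(g+2)/2$ and $3T=(2g+6)/3$. By the Brill--Noether theorem, the curves in some nonempty Zariski open set $\Omega\subset\M_{g}$ have no nonconstant map to $\CP^{1}$ of degree less than $2T$, and no plane model of degree less than $3T$. Since $\M_{g}$ is irreducible, the open set $\Omega\setminus W$ is nonempty. By Theorem \ref{t2}, it does not meet $\M_{g}(c)$. So every plane model $V$ of a curve in $\Omega\setminus W$ satisfies
$$c(V)\geq c+1>\frac{4}{81}\,g\,(g-55).$$

Finally, an injective morphism $C\rightarrow\CP^{2}$ is birational onto its image $V$, and has $c(V)=0$. This is excluded by the last inequality. \qed

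\subsection{Proof of Theorem \ref{t4}}
For the upper bound, define $T$ by $3T=58+27c/g$. The set $W$ of Theorem \ref{t2} then has dimension at most
$$g+18+g\cdot\frac{2g+c+2}{2g+c}\leq 2g+19.$$
Projecting a plane model from one of its points lowers the degree by at least one. Hence every curve in $\M_{g}(c)\setminus W$ has gonality less than $3T-1=57+27c/g$. By (\ref{egon}), these curves lie in a closed set of dimension at most $2g+109+54c/g$.

For the lower bounds, first note that a hyperelliptic curve has a smooth affine model $w^{2}=P(z)$ with $\deg P=2g+1$. This model has a single place at infinity, so its closure in $\CP^{2}$ is cuspidal. Thus $\dim\overline{\M_{g}(0)}\geq 2g-1$, which also settles the case $c<g$. For larger $c$ we use the following construction.

\begin{lem}\label{lmodel}
A curve $C$ of genus $g$ and gonality $k$ has a plane model $V$ with $c(V)\leq(k-1)g$.
\end{lem}

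\begin{proof}
We have $2\leq k\leq g$. Let $z$ be a rational function of degree $k$, and let $p\in C$ be a point where $z$ is finite and unramified. By Riemann--Roch, there is a nonconstant function $w$ whose only pole is $p$, of order $s\leq g+1$.

The map from $C$ to the smooth curve with function field $\C(z,w)$ is totally ramified at $p$ because of $w$, and unramified at $p$ because of $z$. So it has degree one. The image of $(z,w)$ in $\CP^{1}\times\CP^{1}$ has arithmetic genus $(k-1)(s-1)\leq(k-1)g$, so its $\delta$-invariants add up to at most $(k-2)g$.

Let $V$ be the closure in $\CP^{2}$ of the part of this image lying in $\C^{2}$. Since $r_{x}-1\leq\delta_{x}$, the affine points contribute at most $(k-2)g$ to $c(V)$. There are $k+1$ places at infinity, and they contribute at most $k\leq g$.
\end{proof}

If $c\geq g$, Lemma \ref{lmodel} shows that $\M_{g}(c)$ contains all curves of gonality at most $\lfloor c/g\rfloor+1$. The lower bound now follows from (\ref{egon}). \qed

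\subsection{Application}

\subsubsection{Curves over number fields}
The $\overline{\Q}$-points of $\M_{g}$ are Zariski dense, so some of them lie in the open set of Theorem \ref{t3}.

\begin{cor}\label{cnumber}
For every $g\geq 55$, there is a smooth projective curve of genus $g$, defined over a number field, whose associated complex curve admits no injective morphism to $\CP^{2}$. In particular, none of its projective embeddings has a cuspidal projection to the plane.
\end{cor}

\subsubsection{Cuspidal curves of large gonality}
The term $2g$ in Theorem \ref{t4} comes from curves of small gonality. When the gonality is large, the bound drops to about $g$.

\begin{cor}
Let $k\geq 9$. The curves of genus $g$ and gonality at least $k$ which admit an injective morphism to $\CP^{2}$ lie in a closed subset of $\M_{g}$ of dimension at most
$$g+18+\frac{54(g+1)}{k-4}.$$
\end{cor}

\begin{proof}
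Apply Theorem \ref{t2} with $c=0$ and $T=k/3$. Every curve in $\M_{g}(0)\setminus W$ has gonality less than $k$.
\end{proof}

\begin{example}
Smooth plane curves of degree $d\geq 4$ have gonality $k=d-1$ and depend on $g+3d-9$ moduli. Here $3d-9=6g/k-3$. So neither the term $g$ nor the order of the term $g/k$ in this corollary can be lowered.
\end{example}

\end{document}
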